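\documentclass[12pt]{article}

\usepackage{amsmath,amssymb,amsthm,esint}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\def\rd{{\mathbb R}^d}
\def\zn{{\mathbb Z}^\nu}
\def\tn{{\mathbb T}^\nu}
\def\varep{\varepsilon}
\def\be{\mathbf{e}}
\def\cone{\text{\rm cone}}

\begin{document}

\title{\bf Absence of Low-Frequency Band Gaps \\ in Quasi-Periodic Homogenization \\ of Elliptic Systems}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study symmetric elliptic systems in divergence form in $\rd$, $d\ge 2$, with Gevrey
quasi-periodic coefficients of arbitrary contrast. For almost every frequency matrix we prove that the
spectrum contains an interval $[0,E_0]$. At every positive energy in this interval we construct exact
quasi-periodic Bloch waves in all directions outside a set of very small measure.
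For scalar equations we deduce homogenization estimates of order $\varep$ for the wave equation
that hold for all times.
\end{abstract}

\section{Introduction and statement of main results}

This paper is concerned with the spectrum of the self-adjoint operators
\begin{equation}\label{operator}
\mathcal{L}_\varep=-\text{div}\big(A(x/\varep)\nabla\big),\qquad \varep>0,
\end{equation}
in $L^2(\rd;\mathbb{C}^m)$, where $d\ge 2$ and the coefficients are {\it quasi-periodic}:
\begin{equation}\label{quasi}
A(y)=B(\theta+\omega y),\qquad \theta\in\tn=(\mathbb{R}/2\pi\mathbb{Z})^\nu,\quad
\omega\in\mathbb{R}^{\nu\times d}.
\end{equation}
Here $B=(b_{ij}^{\alpha\beta})$, with $1\le i,j\le d$ and $1\le\alpha,\beta\le m$, is a real function on $\tn$ such that
\begin{equation}\label{ellipticity}
b_{ij}^{\alpha\beta}=b_{ji}^{\beta\alpha}\quad\text{ and }\quad
\mu|\xi|^2\le b_{ij}^{\alpha\beta}\xi_i^\alpha\xi_j^\beta\le\mu^{-1}|\xi|^2
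\quad\text{ for }\xi\in\mathbb{R}^{d\times m},
\end{equation}
where $\mu>0$ and repeated indices are summed. We also assume that
\begin{equation}\label{gevrey}
B(\theta)=\sum_{n\in\zn}B_n\,e^{in\cdot\theta},\qquad |B_n|\le C_0\exp(-|n|^\gamma)
\end{equation}
for some $\gamma\in(0,1)$. This holds for every real analytic or Gevrey function $B$.
The oscillation of $B$ is not required to be small.

As $\varep\to0$, the operator $\mathcal{L}_\varep$ homogenizes to an operator
$\mathcal{L}_0=-\text{div}(\widehat{A}\nabla)$ with constant coefficients. This is due to S.~M.~Kozlov
\cite{Kozlov}, who also found smooth correctors when $\omega$ is Diophantine.
Rates of convergence and uniform H\"older estimates for general almost-periodic systems were obtained by
Z.~Shen \cite{Shen}. Lipschitz estimates, bounded correctors and sharp rates followed in
\cite{AS, AGK, SZ}; see \cite{NWXZ} for quasi-periodic coefficients with arbitrary frequencies.

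The spectrum of $\mathcal{L}_0$ is $[0,\infty)$, so the homogenized medium transmits waves of every frequency.
We ask whether the medium itself transmits all long waves, that is, whether the spectrum of $\mathcal{L}_1$ contains an interval $[0,E_0]$.
For periodic coefficients the answer is yes by Floquet--Bloch theory, and the lowest bands
are the basis of the spectral approach to homogenization \cite{CV, BS}.
For quasi-periodic coefficients, a plane wave with wave vector $k$ is coupled to all waves
with wave vectors $k+n\omega$, $n\in\zn$. If $\nu>d$, these are typically dense in $\rd$, and resonances
occur at arbitrarily low energies. A convergence rate, however fast, shows only that the resulting gaps are short.
Similarly, the approximate Bloch waves built from higher-order correctors \cite{BG, DGR}
describe waves for long but finite times; see \cite{DG} for consequences concerning the lower spectrum.

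For Schr\"odinger operators it is known that such resonances can open gaps.
In one dimension the high-energy spectrum is generically a Cantor set \cite{Eliasson},
and there are almost-periodic potentials with Cantor spectrum in every dimension \cite{DFG}.
In the other direction, the Bethe--Sommerfeld conjecture, proved for smooth periodic potentials in \cite{Parnovski},
asserts that there are no gaps at high energies if $d\ge2$.
The work closest to ours is that of Yu.~Karpeshina, L.~Parnovski and R.~Shterenberg \cite{KPS}.
They established this property for $-\Delta+V$, where $V$ is a trigonometric polynomial,
for almost every choice of frequencies. A two-dimensional case was treated earlier in \cite{KS}, and
a related result for one-dimensional lattice operators with several frequencies is proved in \cite{GSV}.
In \cite{KS, KPS} the potential is a small, finite-range perturbation of the kinetic energy.
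In (\ref{operator}) the oscillating part has the same order and the same size as the operator itself.

To state the results, let $Y_0=[0,1]^d$ and let
$$
\mathcal{D}(I)=\fint_{\tn}\text{tr}\big(1_{Y_0}\,1_I(\mathcal{L}_1)\,1_{Y_0}\big)\,d\theta
$$
be the density of states of a Borel set $I\subset\mathbb{R}$.

\begin{theorem}\label{main-theorem-1}
Let $d\ge2$ and suppose that $B$ satisfies (\ref{ellipticity}) and (\ref{gevrey}).
Then, for almost every $\omega\in\mathbb{R}^{\nu\times d}$, there exists $E_0>0$ such that
\begin{equation}\label{no-gap}
[0,E_0\,\varep^{-2}]\subset\text{\rm spec}(\mathcal{L}_\varep)
\quad\text{ for all }\varep>0\text{ and }\theta\in\tn.
\end{equation}
Moreover, for every Borel set $I\subset[0,E_0]$,
\begin{equation}\label{dos}
\mathcal{D}(I)\ge c\int_I E^{\frac d2-1}\,dE.
\end{equation}
The positive constants $E_0$ and $c$ depend only on $B$ and $\omega$.
\end{theorem}

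Up to a constant, the right hand side of (\ref{dos}) is the density of states of $\mathcal{L}_0$.
To our knowledge, (\ref{no-gap}) is new even for $m=1$, $d=2$ and trigonometric polynomials $B$.

Theorem \ref{main-theorem-1} follows from the existence of exact Bloch waves at {\it every} small energy.
We write $B[\xi,\xi']$ for the $m\times m$ matrix $(b_{ij}^{\alpha\beta}\xi_i\xi'_j)$, and
$\lambda_0(k)$ for the largest eigenvalue of $\widehat{A}[k,k]$.

\begin{theorem}\label{main-theorem-2}
Let $d$ and $B$ be as in Theorem \ref{main-theorem-1}. For almost every $\omega$ there exist $E_0,c>0$
with the following property. For every $E\in(0,E_0]$ there is a set $\Xi_E\subset\mathbb{S}^{d-1}$ with
\begin{equation}\label{directions}
|\mathbb{S}^{d-1}\setminus\Xi_E|\le\exp(-E^{-c}),
\end{equation}
such that for each $\be\in\Xi_E$ the equation $\mathcal{L}_1\psi=E\psi$ in $\rd$ has a solution
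\begin{equation}\label{bloch}
\psi(x)=e^{ik\cdot x}\big\{v+\phi(\theta+\omega x)\big\},\qquad k=|k|\,\be.
\end{equation}
Here $v\in\mathbb{C}^m$ is a unit vector, $\phi\in C^\infty(\tn;\mathbb{C}^m)$, and
\begin{equation}\label{bloch-estimate}
|\lambda_0(k)-E|+|\widehat{A}[k,k]v-Ev|\le C\,E^{3/2},\qquad
\|\phi\|_{C^j(\tn)}\le C_j\,E^{1/2}
\end{equation}
for all $j\ge0$. The constants depend only on $B$, $\omega$ and $j$, and
$\Xi_E$, $k$, $v$, $\phi$ do not depend on $\theta$.
\end{theorem}

For scalar equations these waves give homogenization with no restriction on the time. Let $D=-i\nabla$.

\begin{theorem}\label{main-theorem-3}
Let $d$ and $B$ be as in Theorem \ref{main-theorem-1}, and let $m=1$. For almost every $\omega$ there is a
nonnegative function $\lambda\in C^\infty(\rd)$, with $\lambda(k)=\widehat{A}k\cdot k+O(|k|^3)$, such that
\begin{equation}\label{global}
\big\|\Phi(\mathcal{L}_\varep)f-\Phi\big(\varep^{-2}\lambda(\varep D)\big)f\big\|_{L^2(\rd)}
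\le C\,\varep\,\big\{\|f\|_{H^2(\rd)}+\|f\|_{L^1(\rd)}\big\}
\end{equation}
for all $\varep\in(0,1)$, all $\theta$, and all Borel functions $\Phi$ with $|\Phi|\le1$.
The constant $C$ depends only on $B$ and $\omega$. If $f$ is a Schwartz function and $R>0$, then
\begin{equation}\label{local}
\|\Phi(\mathcal{L}_\varep)f-\Phi(\mathcal{L}_0)f\|_{L^2(B(0,R))}\le C_{f,R}\,\varep,
\end{equation}
where $C_{f,R}$ is independent of $\varep$, $\theta$ and $\Phi$.
\end{theorem}

\begin{remark}
{\rm For $\varep\ge0$ let $u_\varep$ solve $\partial_t^2u_\varep+\mathcal{L}_\varep u_\varep=0$ with
$u_\varep(0)=f$ and $\partial_tu_\varep(0)=0$. Taking $\Phi(E)=\cos(t\sqrt{E})$ in (\ref{local}), we obtain
$$
\sup_{t\in\mathbb{R}}\|u_\varep(t)-u_0(t)\|_{L^2(B(0,R))}\le C_{f,R}\,\varep.
$$
In the global estimate (\ref{global}) one cannot in general replace the multiplier by $\mathcal{L}_0$, because of the
dispersion that is already present in periodic media \cite{SS}.}
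\end{remark}

\begin{remark}
{\rm As in \cite{KPS}, the exceptional null set of frequencies depends on the coefficients and is not explicit.
The theorems therefore say nothing about a prescribed Diophantine matrix $\omega$, or about a
lower-dimensional family such as the block matrices in \cite[Section 8]{Shen}.}
\end{remark}

We now describe the proof. Substituting (\ref{bloch}) into the equation gives an infinite Hermitian system
$T(k,E)u=0$ on $\zn$. A site $n$ obstructs its solution at scale $N$ if $k+n\omega$ lies in a certain
singular set $S_N(\omega,E)\subset\rd$, defined in Section 2. In Sections 3 and 4 we show that this set has very small
measure for every small $E$. This part follows the multiscale method of J.~Bourgain \cite{Bourgain},
based on Cartan's estimate as in \cite{BGS} and on semi-algebraic elimination of frequencies;
see also \cite{JLS}, and \cite{Shi, KPS} for its use in momentum space.
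Our operator is unbounded and has no small off-diagonal part, so we give complete proofs.
Ellipticity takes the place of a small coupling constant in the first step.

A volume estimate is not enough for Theorem \ref{main-theorem-1}. Once $E$ is fixed, $k$ is confined to a
hypersurface $\Gamma_E$, and a translate $\Gamma_E+n\omega$ could lie inside the singular set.
The main new step is Lemma \ref{lemma-sweep}. A curved piece of hypersurface that moves along a curve sweeps out volume.
Hence, for fixed $E$, the translations that place a sizeable piece of $\Gamma_E$ inside $S_N$ lie near a finite set.
As $E$ varies they lie near a curve, which is a thin set precisely when $d\ge2$.
A single further elimination of frequencies then removes these translations for all energies at once.
The curvature comes from homogenization, since the function $\lambda_0$ is uniformly convex.
In Section 6 we solve the equations at the sites $n\ne0$ and extend the solution smoothly in $(k,E)$, in the
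manner of the Lyapunov--Schmidt scheme of \cite{CW}.
Theorems \ref{main-theorem-1} and \ref{main-theorem-2} are proved in Section 7, and Theorem \ref{main-theorem-3} in Section 8.

Throughout the paper we fix $a\ge1$ and take $\omega$ in $\Omega=[-a,a]^{\nu\times d}$.
Elements $n\in\zn$ are row vectors, $|n|$ is the maximum norm, and $\Lambda_N=\{n:|n|\le N\}$.
For other vectors and matrices $|\cdot|$ is the Euclidean norm, and $\|\cdot\|$ denotes an $\ell^2$, $L^2$ or operator norm.
An {\it $r$-cube} is a closed cube $Q(x,r)$ with center $x$ and side $2r$.
Until a frequency is fixed in Section 6, constants depend only on $d$, $m$, $\nu$, $\mu$, $\gamma$, $C_0$ and $a$.

\section{The shifted cell operator and local inverses}

Given $k$ and $E$, put $\xi_n=k+n\omega$ and let $T=T(k,E)$ be the matrix on $\zn$ with $m\times m$ blocks
\begin{equation}\label{T}
T(n,n')=B_{n-n'}[\xi_n,\xi_{n'}]-E\,\delta_{nn'}I.
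\end{equation}
It is Hermitian when $(k,E)$ is real. For a rapidly decreasing sequence $u$,
\begin{equation}\label{duality}
(\mathcal{L}_1-E)\Big\{e^{ik\cdot x}\sum_nu(n)e^{in\cdot(\theta+\omega x)}\Big\}
=e^{ik\cdot x}\sum_n(Tu)(n)e^{in\cdot(\theta+\omega x)}.
\end{equation}
Sequences may take values in $\mathbb{C}^m$ or in $\mathbb{C}^{m\times m}$.
We write $\delta_p$ for the sequence equal to $I$ at $p$ and to zero elsewhere, and
$T_\Lambda=1_\Lambda T1_\Lambda$ for the restriction to $\Lambda\subset\zn$.

Let $X$ be either $\zn$ or $\zn_*=\zn\setminus\{0\}$. Let $w(n)=c_*(1+|n|)^\nu$, where $c_*$ is chosen so that
$\sum_nw(n)^{-2}=1/4$. For real $(k,E)$ and an integer $N\ge4$, we call a site $p\in X$ {\it $N$-regular in $X$} if there is
a matrix-valued $g$, supported in $X\cap(p+\Lambda_N)$, such that $r=T_Xg-\delta_p$ satisfies
\begin{equation}\label{regular}
\sum_{n\in X}w(n-p)^2\Big\{e^{-2N}|g(n)|^2+e^{2|n-p|^\gamma/N}|r(n)|^2\Big\}<1.
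\end{equation}
When $X$ is not mentioned, $X=\zn$. By the Cauchy inequality, (\ref{regular}) implies
\begin{equation}\label{regular-1}
\sum_n|g(n)|\le\tfrac12e^N\quad\text{ and }\quad\sum_ne^{|n-p|^\gamma/N}|r(n)|\le\tfrac12.
\end{equation}
Regularity is preserved when $N$ increases. An $N$-regular site $p$ with $|p|>N$ is also $N$-regular in $\zn_*$.
Define the {\it singular set}
$$
S_N(\omega,E)=\big\{k\in\rd:\ \text{the site } 0\text{ is not }N\text{-regular at }(k,E)\big\}.
$$
Since $T(k+p\omega,E)(n,n')=T(k,E)(n+p,n'+p)$, the site $p$ is $N$-regular if and only if $k+p\omega\notin S_N(\omega,E)$.

\begin{lemma}\label{lemma-poly}
There is a real polynomial $P_N$ of degree at most $CN^\nu$ such that
$k\in S_N(\omega,E)$ if and only if $P_N(\omega,k,E)\ge0$.
\end{lemma}

\begin{proof}
Regard $g$ as a real vector with $2m^2|\Lambda_N|$ components. The left hand side of (\ref{regular}) has the form
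$g^tMg+2\beta^tg+c$, where $M$ is positive definite. By (\ref{gevrey}) the series converge, and the entries of
$M$, $\beta$, $c$ are polynomials of degree at most four in $(\omega,k,E)$.
The minimum over $g$ is $c-\beta^tM^{-1}\beta$. We may take $P_N=(c-1-\beta^tM^{-1}\beta)\det M$.
\end{proof}

The next lemma starts the multiscale analysis. Its proof is a Combes--Thomas argument.

\begin{lemma}\label{lemma-elliptic}
There exists $N_*$ with the following property. Let $N\ge N_*$, $p\in X$ and $\varrho\ge\exp(-N^{\gamma/2})$.
If $|\xi_n|\ge\varrho$ on $\Lambda=X\cap(p+\Lambda_N)$ and $|E|\le\mu\varrho^2/2$, then $p$ is $N$-regular in $X$.
\end{lemma}

\begin{proof}
Applying (\ref{ellipticity}) to $\sum_n\xi_n\otimes u(n)e^{in\cdot\theta}$ and integrating over $\tn$, we obtain
$$
\langle T_\Lambda u,u\rangle\ge\sum_{n\in\Lambda}(\mu|\xi_n|^2-E)|u(n)|^2
\ge\frac\mu2\sum_{n\in\Lambda}|\xi_n|^2|u(n)|^2.
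$$
Thus $H(n,n')=|\xi_n|^{-1}T_\Lambda(n,n')|\xi_{n'}|^{-1}$ satisfies $H\ge\mu/2$ and
$|H(n,n')|\le Ce^{-|n-n'|^\gamma}$. Conjugation by $\exp(c_0|n-p|^\gamma)$ changes $H$ by an operator of norm at most
$C\sum_ne^{-|n|^\gamma}(e^{c_0|n|^\gamma}-1)$. This is less than $\mu/4$ for a suitable $c_0\in(0,1/2)$.
Hence $g=T_\Lambda^{-1}\delta_p$ satisfies
$$
|g(n)|\le C\,|\xi_n|^{-1}|\xi_p|^{-1}e^{-c_0|n-p|^\gamma}\le C\varrho^{-2}.
$$
The remainder $r$ vanishes on $\Lambda$. If $n\in X\setminus\Lambda$, then $|n-p|>N$ and
$$
|r(n)|\le C\,\frac{|\xi_n|}{|\xi_p|}\sum_{n'}e^{-|n-n'|^\gamma-c_0|n'-p|^\gamma}
\le C\Big(1+\frac{|n-p|}{\varrho}\Big)e^{-c_0|n-p|^\gamma}.
$$
Since $\varrho^{-1}\le\exp(N^{\gamma/2})$, these bounds give (\ref{regular}) for large $N$.
\end{proof}

Taking $N=N_*$ and $\varrho=(2/\mu)^{1/2}$, we find $R_0$ such that
\begin{equation}\label{bounded}
S_N(\omega,E)\subset B(0,R_0)\quad\text{ for all }N\ge N_*\text{ and }|E|\le1.
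\end{equation}

In the rest of this section $N$ is sufficiently large, $L$ is an integer, $(k,E)$ is real, $(k',E')$ is complex, and
\begin{equation}\label{standing}
N\le L\le e^{\sqrt N},\qquad|k|\le L,\qquad|E|\le1,\qquad|k'-k|+|E'-E|\le e^{-4N}.
\end{equation}
Regularity refers to $(k,E)$, and $T'=T(k',E')$. If $n$ or $n'$ belongs to $\Lambda_{7L}$, then
\begin{equation}\label{entries}
|T'(n,n')|\le CL^2e^{-\frac12|n-n'|^\gamma},\qquad
|(T'-T)(n,n')|\le CL\,e^{-4N}e^{-\frac12|n-n'|^\gamma}.
\end{equation}

\begin{lemma}\label{lemma-max}
Suppose that all sites of $Y\subset X\cap\Lambda_{6L}$ are $N$-regular in $X$.
Let $u$ have finite support in $X$, and assume that $|T'u|\le h$ on $X\cap(Y+\Lambda_N)$. Then, for every $p\in X$,
$$
|u(p)|\le\max\Big\{2e^Nh,\ \sup_{n\notin Y}e^{-|n-p|^\gamma/N}|u(n)|\Big\}.
$$
\end{lemma}

\begin{proof}
Let $u^\sharp(p)=\sup_ne^{-|n-p|^\gamma/N}|u(n)|$. For $p\in Y$, take $g$ and $r$ as in (\ref{regular}).
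Since $T$ is Hermitian,
$$
u(p)=\sum_{n\in X}g(n)^*(Tu)(n)-\sum_{n\in X}r(n)^*u(n).
$$
By (\ref{entries}), $|Tu|\le h+CLe^{-4N}u^\sharp(p)$ on the support of $g$. Thus (\ref{regular-1}) gives
$|u(p)|\le\frac12e^Nh+\frac34u^\sharp(p)$ for $p\in Y$.
Now let $p\in X$ be arbitrary. As $u^\sharp(n)\le e^{|n-p|^\gamma/N}u^\sharp(p)$, we obtain
$$
e^{-|n-p|^\gamma/N}|u(n)|\le\tfrac12e^Nh+\tfrac34u^\sharp(p)\quad\text{ for }n\in Y.
$$
If the supremum defining $u^\sharp(p)$ is attained in $Y$, then $u^\sharp(p)\le2e^Nh$.
Otherwise it equals the supremum over $n\notin Y$.
\end{proof}

Restricting $T$ to a box may create small eigenvalues near the boundary. We avoid them by adding an absorbing term.

\begin{lemma}\label{lemma-absorb}
Let $Y$ be as in Lemma \ref{lemma-max} and $\Lambda=X\cap\Lambda_{7L}$. Then the matrix
$$
W_Y(k',E')=T'_\Lambda+i\,1_{\Lambda\setminus Y}
$$
is invertible on $\ell^2(\Lambda;\mathbb{C}^m)$, and $\|W_Y(k',E')^{-1}\|\le e^{3N}$.
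\end{lemma}

\begin{proof}
Let $f=W_Y(k,E)u$ and $t=\|1_{\Lambda\setminus Y}u\|$. Taking the imaginary part of $\langle f,u\rangle$, we see that
$t^2\le\|f\|\|u\|$. Also, $|Tu|\le\|f\|+t$ on $\Lambda$. By Lemma \ref{lemma-max},
$$
\|u\|\le2|\Lambda|^{1/2}e^N\big\{\|f\|+\|f\|^{1/2}\|u\|^{1/2}\big\}.
$$
It follows that $\|W_Y(k,E)^{-1}\|\le8|\Lambda|e^{2N}\le\frac12e^{3N}$.
The bound at $(k',E')$ follows from (\ref{entries}) and a Neumann series.
\end{proof}

\begin{lemma}\label{lemma-cut}
Suppose that all sites with $L<|n|\le5L$ are $N$-regular. Let $u$ be supported in $\Lambda_{7L}$, with
$T'u=0$ on $\Lambda_{6L}\setminus\{0\}$. Then $r=T'(1_{\Lambda_{3L}}u)-\delta_0\,(T'u)(0)$ satisfies
\begin{equation}\label{cut}
|r(n)|\le CL^{\nu+2}\,\|u\|_\infty\exp\Big(-\frac{L^\gamma}{N}-\frac{2|n|^\gamma}{L}\Big)
\quad\text{ for all }n\in\zn.
\end{equation}
\end{lemma}

\begin{proof}
Lemma \ref{lemma-max}, with $Y=\{L<|n|\le5L\}$ and $h=0$, gives
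$|u(n')|\le e^{-L^\gamma/N}\|u\|_\infty$ for $2L\le|n'|\le4L$.
Up to a sign, $r(n)$ is the sum of $T'(n,n')u(n')$ over those $n'\in\Lambda_{7L}$ for which exactly one of $n$, $n'$
lies in $\Lambda_{3L}$. In each term either $2L\le|n'|\le4L$ or $|n-n'|\ge L$. By (\ref{entries}), each term is therefore at most
$$
CL^2\|u\|_\infty\,e^{-L^\gamma/N}e^{-\frac14|n-n'|^\gamma}.
$$
It remains to note that $2|n|^\gamma/L\le\frac14|n-n'|^\gamma+14$.
\end{proof}

\section{Semi-algebraic sets and elimination of frequencies}

A subset of a Euclidean space has {\it complexity at most $D$}, where $D\ge2$, if it is a Boolean combination of at most
$D$ sets $\{P>0\}$, with $P$ a real polynomial of degree at most $D$. The size of the coefficients plays no role.
The complexity of a map is that of its graph. For a set $S$ in a product space, $S_y=\{t:(y,t)\in S\}$.
In this section and in Section 5, $C$ depends only on the dimensions of the spaces involved.
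We use the following standard facts; see \cite[Chapters 5, 7 and 14]{BPR} and \cite[Chapters 6 and 7]{vdD}.

\begin{itemize}
\item[(S1)] A set defined from sets of complexity at most $D$ by a fixed first-order formula has complexity at most $D^C$.
This applies to projections, interiors, boundaries and neighborhoods, and to conditions on derivatives of order at most two.
\item[(S2)] A set of complexity at most $D$ has at most $D^C$ connected components.
\item[(S3)] If $S$ has complexity at most $D$, there is a map $y\mapsto t(y)\in S_y$ of complexity at most $D^C$,
defined where $S_y\neq\emptyset$. (The usual rule for definable choice is a fixed first-order formula.)
\item[(S4)] A semi-algebraic map on a subset of $\mathbb{R}^p$ is defined and $C^1$ near each point of its domain outside a set of dimension less than $p$.
A semi-algebraic subset of $\mathbb{R}^p$ with empty interior is a $C^2$ hypersurface near each of its points outside a set of
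dimension at most $p-2$.
\end{itemize}

We shall use (S1) without comment. Let $S\subset Q(0,D)$ have complexity at most $D$, and let $0<r\le1$.
Each line meets $S$ in at most $D^C$ intervals. By thickening or shrinking $S$ in one coordinate at a time, we obtain
\begin{equation}\label{tube}
|S+Q(0,r)|\le|S|+D^Cr,\qquad
\big|\{x\in S:\ Q(x,r)\not\subset S\}\big|\le D^Cr.
\end{equation}
In particular, $|S|\le D^Cr$ if $S$ contains no $r$-cube. If $f:S\to Q(0,D)$ has complexity at most $D$, then
\begin{equation}\label{variation}
\int_S|\nabla f|\le D^C.
\end{equation}
Indeed, on a line parallel to the $x_i$-axis, the set where $f$ is $C^1$ and $\partial_if_j$ has a given sign
consists of at most $D^C$ intervals.

The three lemmas below are versions of Lemmas 1.18 and 1.20 in \cite{Bourgain}. We prove them in the form needed here.

\begin{lemma}\label{lemma-parameter}
Let $S\subset\mathbb{R}^p\times Q(0,D)$ be compact and of complexity at most $D$, with $|S_y|\le\eta$ for all $y\in\mathbb{R}^p$.
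Let $J=2^p$. Then
$$
\big|\{(t_1,\dots,t_J):\ t_1,\dots,t_J\in S_y\text{ for some }y\}\big|\le D^C\eta.
$$
\end{lemma}

\begin{proof}
First let $p=1$. The set $I(t)=\{y:t\in S_y\}$ is a union of at most $D^C$ disjoint compact intervals.
If $I(t_1)$ meets $I(t_2)$, then an endpoint of one of these two sets belongs to the other.
For fixed $t_1$, the set of $t_2$ such that $I(t_2)$ contains an endpoint of $I(t_1)$ has measure at most $D^C\eta$.
The claim follows by symmetry and Fubini's theorem.
For $p>1$, apply this argument to the last coordinate of $y$, with the other coordinates fixed.
The result is a compact family of sets of pairs with $p-1$ parameters, and we conclude by induction.
\end{proof}

\begin{lemma}\label{lemma-one}
Let $D\ge a$, and let $S\subset\Omega\times Q(0,D)\subset\Omega\times\rd$ have complexity at most $D$.
Suppose that no $S_\omega$ contains an $\eta$-cube, where $0<\eta\le1$.
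Let $\mathcal{N}\subset\zn$ be a finite set on which $|n|\ge K\ge2\sqrt d$. Then
$$
\big|\{\omega:\ n\omega\in S_\omega\text{ for some }n\in\mathcal{N}\}\big|\le D^C\big(K^{-1}+|\mathcal{N}|\,\eta\big).
$$
\end{lemma}

\begin{proof}
For $1\le i\le\nu$, let $\Omega_i$ be the set of $\omega$ for which there is a real row vector $v\in\mathbb{R}^\nu$ with
$$
|v_i|\ge K\quad\text{ and }\quad(\omega',v\omega')\in S\ \text{ for all }\omega'\in Q(\omega,\eta).
$$
By (\ref{tube}), each set $\{\omega:n\omega\in S_\omega\}$ with $n\in\mathcal{N}$ is contained in $\bigcup_i\Omega_i$
up to measure $D^C\eta$. It therefore suffices to estimate $|\Omega_i|$.

Choose $v=v(\omega)$ on $\Omega_i$ by (S3), and put $t(\omega)=v(\omega)\omega\in Q(0,D)$.
Let $V$ be the set of interior points of $\Omega_i$ near which $v$ is $C^1$ and at which $|\nabla t|\le K/2$.
By (S4) and (\ref{variation}), $|\Omega_i\setminus V|\le D^CK^{-1}$.

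Suppose that $Q(\omega_0,\eta)\subset V$. For $h\in\rd$ with $|h|\le\eta$, let $\omega_h$ be obtained by adding $h$ to the
$i$-th row of $\omega_0$. Since $\omega_0\in Q(\omega_h,\eta)$, we have
$$
\Psi(h):=v(\omega_h)\omega_0=t(\omega_h)-v_i(\omega_h)\,h\in S_{\omega_0}.
$$
The function $v_i(\omega_h)$ has constant sign. Hence, with a fixed choice of sign,
$$
\pm\big(\Psi(h)-\Psi(0)\big)\cdot h\ge\tfrac12K|h|^2.
$$
By Brouwer's theorem, the range of $\Psi$ contains the closed ball with center $\Psi(0)$ and radius $K\eta/2$.
This ball contains an $\eta$-cube, contrary to the assumption. Thus $V$ contains no $\eta$-cube, and $|V|\le D^C\eta$.
\end{proof}

\begin{lemma}\label{lemma-many}
Let $D\ge a$ and $0<\eta\le 1$, and let $S\subset\Omega\times Q(0,D)^J\subset\Omega\times(\rd)^J$ have complexity at most $D$.
For $1\le j\le J$, let $\mathcal{N}_j\subset\zn$ be a finite set on which $|n|\ge K_j\ge2\sqrt d$.
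Then the set of $\omega$ such that $|S_\omega|<\eta^{dJ}$ and $(n_1\omega,\dots,n_J\omega)\in S_\omega$ for some
$n_j\in\mathcal{N}_j$ has measure at most
$$
D^C\sum_{j=1}^J|\mathcal{N}_1|\cdots|\mathcal{N}_{j-1}|\,\big(K_j^{-1}+|\mathcal{N}_j|\,\eta\big).
$$
\end{lemma}

\begin{proof}
Put $S^J=S$, and let $S^{j-1}$ be the set of $(\omega,t_1,\dots,t_{j-1})$ over which the slice of $S^j$ contains an $\eta$-cube.
If $|S_\omega|<\eta^{dJ}$, then $\omega\notin S^0$ by Fubini's theorem. For $\omega$ as in the statement, there is thus an index $j$ with
$$
(\omega,n_1\omega,\dots,n_{j-1}\omega)\notin S^{j-1}\quad\text{ and }\quad(\omega,n_1\omega,\dots,n_j\omega)\in S^j.
$$
Fix $j$ and $n_1,\dots,n_{j-1}$. Apply Lemma \ref{lemma-one} to the set of $(\omega,t)$ for which the first relation holds
and $(\omega,n_1\omega,\dots,n_{j-1}\omega,t)\in S^j$. Summing over $j$ and $n_1,\dots,n_{j-1}$ gives the result.
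\end{proof}

\section{Estimates of the singular set}

Let $b$ be the least integer with $b\gamma\ge\nu+5$, and put
\begin{equation}\label{parameters}
J=2^{d+1},\qquad G=b(\nu J+2),\qquad\sigma=\tfrac12G^{-J},\qquad q=\kappa\,G^J.
\end{equation}
The integer $\kappa\ge4$ depends only on $d$ and $\nu$ and is chosen below. Note that $\sigma<\gamma/2$ and $q\sigma\ge2$.
For a large integer $N_0$, define
\begin{equation}\label{scales}
N_s=N_0^{q^s},\qquad E_1=\tfrac12\mu\exp\big(-2N_1^{\gamma/2}\big).
\end{equation}

\begin{theorem}\label{theorem-singular}
If $N_0$ is sufficiently large, there is a set $\Omega'\subset\Omega$ with $|\Omega'|\le1/N_0$ such that, for
$\omega\in\Omega\setminus\Omega'$ and all $s\ge0$,
\begin{equation}\label{singular}
|S_{N_s}(\omega,E)|\le\exp(-N_s^\sigma)\quad\text{ whenever }|E|\le E_1.
\end{equation}
\end{theorem}

We will use Cartan's estimate \cite[Section 11.3]{Levin}: if $h$ is holomorphic for $|\zeta|\le2eR$, $h(0)=1$, and $\eta>0$ is small, then
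\begin{equation}\label{cartan}
\log|h(\zeta)|\ge-\log(15e^3/\eta)\,\log\max_{|z|\le2eR}|h(z)|
\end{equation}
for all $|\zeta|\le R$ outside a union of discs whose radii add up to at most $\eta R$.

\begin{proof}
For $N=N_0$ and $N=N_1$, Lemma \ref{lemma-elliptic} shows that $S_N(\omega,E)$ is covered by $|\Lambda_N|$ balls of radius
$\exp(-N^{\gamma/2})$. This gives (\ref{singular}) for $s=0,1$ and every $\omega$.

Let $s\ge1$ and write $\ell=N_{s-1}$, $N=N_s$, $N'=N_{s+1}$. Consider the frequencies for which (\ref{singular}) holds
at the scales $\ell$ and $N$. We will show that, apart from a set of measure at most $1/N$, they also satisfy
(\ref{singular}) at the scale $N'$. Since $\sum_{s\ge1}N_s^{-1}\le N_0^{-1}$, this proves the theorem.

\medskip
\noindent{\it Step 1. An annulus of regular sites.} For $1\le j\le J$, let
$$
M_j=N^{\kappa G^{j-1}},\qquad\mathcal{N}_j=\{n:\ M_j<|n|\le6M_j^b\}.
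$$
Note that $7M_J^b\le N'$ and $(N')^\sigma=M_1^{1/2}$.
Let $S$ be the set of $(\omega,t_1,\dots,t_J)$ for which there exist $|k|\le R_0$ and $|E|\le E_1$ with
$k+t_j\in S_\ell(\omega,E)$ for all $j$. By Lemma \ref{lemma-poly} and (\ref{bounded}), it has complexity at most $\ell^C$,
and $|t_j|\le2R_0$ on $S$. For the frequencies under consideration, Lemma \ref{lemma-parameter} gives
$$
|S_\omega|\le\ell^C\exp(-\ell^\sigma)<\eta^{dJ},\quad\text{ where }\eta=\exp(-\ell^{\sigma/2}).
$$
We apply Lemma \ref{lemma-many}. By the choice of $G$, for $j\ge2$,
$$
|\mathcal{N}_1|\cdots|\mathcal{N}_{j-1}|\,M_j^{-1}\le(13M_{j-1}^b)^{\nu J}M_{j-1}^{-G}\le M_1^{-1}.
$$
The terms containing $\eta$ are also less than $M_1^{-1}$ if $N_0$ is large.
The excluded set thus has measure at most $\ell^{C_1}N^{-\kappa}$, where $C_1$ depends only on $d$ and $\nu$.
We fix $\kappa\ge C_1+1$, so that this is at most $1/N$.
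For every remaining $\omega$, and all $|k|\le R_0$ and $|E|\le E_1$, there is an index $j$ such that all sites of $\mathcal{N}_j$ are $\ell$-regular.

\medskip
\noindent{\it Step 2. Inversion in the center of the annulus.}
Fix such an $\omega$, and fix $E$ and $j$. Write $M=M_j$, $L=M^b$ and $\rho=e^{-5\ell}$.
Let $k_0$, with $|k_0|\le R_0$, be a point at which all sites of $\mathcal{N}_j$ are $\ell$-regular.
In the notation of Lemma \ref{lemma-absorb} with $X=\zn$, put
$$
\Pi=1_{\Lambda_M},\qquad W(k)=W_{\Lambda_{6L}}(k,E),\qquad W_0(k)=W_{\mathcal{N}_j}(k,E)=W(k)+i\Pi.
$$
For complex $k$ with $|k-k_0|\le e^{-4\ell}$, that lemma gives $\|W_0(k)^{-1}\|\le e^{3\ell}$. Hence
$$
\Theta(k)=W(k)W_0(k)^{-1}\Pi=\Pi-i\,\Pi\,W_0(k)^{-1}\Pi
$$
is holomorphic there, with norm at most $e^{4\ell}$. We regard it as a matrix on the range of $\Pi$, which has dimension at most $CM^\nu$.

Since $N^\sigma\ge\ell^2$, the set of real $k$ at which some site of $\Lambda_{6L}$ fails to be $N$-regular has measure at most
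$|\Lambda_{6L}|e^{-\ell^2}<|B(k_0,\rho)|$. Choose $k_1\in B(k_0,\rho)$ outside this set.
By Lemma \ref{lemma-absorb} at the scale $N$, $\|W(k_1)^{-1}\|\le e^{3N}$. The resolvent identity then gives
$$
\Theta(k_1)^{-1}=\Pi+i\,\Pi\,W(k_1)^{-1}\Pi,\qquad\log|\det\Theta(k_1)|\ge-CNM^\nu.
$$
For each $\be\in\mathbb{S}^{d-1}$, apply (\ref{cartan}) to $h(\zeta)=\det\Theta(k_1+\zeta\be)/\det\Theta(k_1)$, with $R=2\rho$ and
$\eta=e^{-M}$. Using polar coordinates about $k_1$ and $N\le M$, we find that
\begin{equation}\label{det}
\log|\det\Theta(k)|\ge-CM^{\nu+2}
\end{equation}
for all real $k\in B(k_0,\rho)$ outside a set of measure at most $C\rho^de^{-M}$.

\medskip
\noindent{\it Step 3. The new local inverse.}
Let $k\in B(k_0,\rho)$ satisfy (\ref{det}), and put $u=W_0(k)^{-1}\Theta(k)^{-1}\delta_0$.
By (\ref{det}) and the bound on $\|\Theta(k)\|$, we have $\|u\|_\infty\le\exp(M^{\nu+3})$.
Also $W(k)u=\delta_0$, so that $T(k,E)u=\delta_0$ on $\Lambda_{6L}$.
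We apply Lemma \ref{lemma-cut} at the scale $\ell$ and the base point $(k_0,E)$. As $L^\gamma/\ell\ge M^{\nu+4}$, the sequence
$g=1_{\Lambda_{3L}}u$ satisfies
$$
|(Tg-\delta_0)(n)|\le\exp\big(-\tfrac12M^{\nu+4}-2|n|^\gamma/L\big).
$$
Since $N'\ge7L\ge M^{\nu+5}$, inequality (\ref{regular}) holds at the scale $N'$, and $k\notin S_{N'}(\omega,E)$.

For each $j$, the set of admissible points $k_0$ can be covered by $C\rho^{-d}$ balls $B(k_0,\rho)$ with admissible centers.
By Step 1 and (\ref{bounded}), these balls together cover $S_{N'}(\omega,E)$. Therefore
$|S_{N'}(\omega,E)|\le Ce^{-M_1}\le\exp(-(N')^\sigma)$.
\end{proof}

\section{Translates of curved hypersurfaces}

We call $k\in F\subset\rd$ a {\it round point} of $F$ if some closed ball of radius one has $k$ on its boundary
and contains all points of $F$ sufficiently close to $k$. A set is {\it round} if all of its points are round.
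The round points of any set form a round set, and (S1) applies to this operation. Let
$$
\cone(F)=\{tk:\ 0\le t\le1,\ k\in F\}.
$$
The next lemma is the place where the assumption $d\ge2$ is used.

\begin{lemma}\label{lemma-sweep}
Let $d\ge2$, and let $\Gamma,S\subset\mathbb{R}\times\rd$ have complexity at most $D$. Suppose that for every $E\in\mathbb{R}$,
the set $\Gamma_E$ is round and lies in the closed unit ball, while $S_E\subset Q(0,D)$ and $|S_E|\le\eta$. For $0<\delta<1$, let
$$
\mathcal{T}_E=\big\{t\in\rd:\ \cone\big(\Gamma_E\cap(S_E-t)\big)\text{ contains a }\delta\text{-cube}\big\}.
$$
Then
\begin{equation}\label{sweep}
\Big|\bigcup_{E\in\mathbb{R}}\mathcal{T}_E\Big|\le D^C\,\eta\,\delta^{-2d}.
\end{equation}
\end{lemma}

\begin{proof}
We first fix $E$. A round set has empty interior. By (S4), $\Gamma_E$ coincides, up to a set of dimension at most $d-2$,
with the set $\Gamma^\circ$ of points near which it is a $C^2$ hypersurface.
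Let $\mathbf{n}(k)$ be the unit normal to $\Gamma^\circ$ that points into the touching ball.
With this orientation all principal curvatures are at least one. Thus $\mathbf{n}:\Gamma^\circ\to\mathbb{S}^{d-1}$ is a local
diffeomorphism whose Jacobian has absolute value at least one. Its fibers are discrete, so by (S2) they have at most $D^C$ points.
The area formula gives
\begin{equation}\label{gauss}
\mathcal{H}^{d-1}\big(\{k\in\Gamma^\circ:\ |\be\cdot\mathbf{n}(k)|\le\beta\}\big)\le D^C\beta
\end{equation}
for every unit vector $\be$ and every $\beta>0$.

For $t\in\mathcal{T}_E$, put $\Gamma(t)=\Gamma^\circ\cap(S_E-t)$. The volume of the cone over $\Gamma(t)$ is at most
$\mathcal{H}^{d-1}(\Gamma(t))$, and hence $\mathcal{H}^{d-1}(\Gamma(t))\ge\delta^d$.
Choosing $\beta$ so that the right hand side of (\ref{gauss}) equals $\delta^d/2$, we obtain
\begin{equation}\label{flux}
\int_{\Gamma(t)}|\be\cdot\mathbf{n}|\,d\mathcal{H}^{d-1}\ge D^{-C}\delta^{2d}
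\quad\text{ for all }t\in\mathcal{T}_E\text{ and }|\be|=1.
\end{equation}

Let $I_E^i$ be the projection of $\mathcal{T}_E$ to the $i$-th coordinate axis. By (S3) there is a curve
$\tau\mapsto t(\tau)\in\mathcal{T}_E$, defined on $I_E^i$ and of complexity at most $D^C$, with $t_i(\tau)=\tau$.
Outside a finite set it is $C^1$, and $|t'(\tau)|\ge1$. The map
$$
(\tau,k)\mapsto k+t(\tau),\qquad\tau\in I_E^i,\quad k\in\Gamma^\circ,
$$
has Jacobian $|t'(\tau)\cdot\mathbf{n}(k)|$, and its value lies in $S_E$ when $k\in\Gamma(t(\tau))$.
On the set where the Jacobian is nonzero, its fibers are discrete and so have at most $D^C$ points.
By (\ref{flux}) and the area formula,
$$
D^{-C}\delta^{2d}\,|I_E^i|\le\int_{I_E^i}\int_{\Gamma(t(\tau))}|t'(\tau)\cdot\mathbf{n}|\,d\mathcal{H}^{d-1}\,d\tau
\le D^C|S_E|.
$$
Thus $|I_E^i|\le\eta':=D^C\eta\,\delta^{-2d}$, and every point of $I_E^i$ lies within distance $\eta'$ of the finite set $\partial I_E^i$.

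We now let $E$ vary. Since $\mathcal{T}_E\subset Q(0,D+1)$, we may assume that $\eta'\le1$. The semi-algebraic set
$$
\big\{(E,\tau_1,\tau_2):\ \tau_1\in\partial I_E^1,\ \tau_2\in\partial I_E^2\big\}
$$
has finite fibers over $E$, so its dimension is at most one. Its projection $Z$ to the $(\tau_1,\tau_2)$-plane has area zero
and complexity at most $D^C$. If $t\in\bigcup_E\mathcal{T}_E$, then $(t_1,t_2)\in Z+Q(0,\eta')$.
The estimate (\ref{sweep}) now follows from (\ref{tube}).
\end{proof}

\section{Construction of Bloch correctors}

In this section we solve the equations $(TU)(n)=0$, $n\neq0$, with $U(0)=I$. We begin with the finite approximations.
For $s\ge1$, let $L_s=N_s^b$ and $\Lambda^s=\Lambda_{7L_s}\setminus\{0\}$, and put
$$
W_s=T_{\Lambda^s}+i\,1_{\Lambda_{7L_s}\setminus\Lambda_{6L_s}}.
$$
Wherever $W_s$ is invertible on $\ell^2(\Lambda^s;\mathbb{C}^m)$, define
\begin{equation}\label{U-s}
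u_s=\delta_0-W_s^{-1}1_{\Lambda^s}T\delta_0,\qquad U_s=1_{\Lambda_{3L_s}}u_s.
\end{equation}
For real $(k,E)$, let $\Sigma_s(k,E)$ be the Hermitian part of the matrix $(TU_s)(0)$.
Let $F_s(\omega,E)$ be the set of $k$ with $|k|\le1$ such that $W_s$ is invertible and the largest eigenvalue of $\Sigma_s(k,E)$ is zero.
Let $\Gamma_s(\omega,E)$ be the set of round points of $F_s(\omega,E)$, and let
$$
S_s^+(\omega,E)=S_{N_s}(\omega,E)+Q(0,e^{-N_s}).
$$
The entries of $\Sigma_s$ are rational functions of $(\omega,k,E)$ of degree at most $CL_s^\nu$.
Hence $\Gamma_s$ and $S_s^+$, as sets of triples $(\omega,E,k)$, have complexity at most $N_s^C$.

\begin{lemma}\label{lemma-frequency}
There is an integer $b'>b$ such that the following holds with $K_s=N_s^{b'}$, provided that $N_0$ is sufficiently large.
For all $\omega\in\Omega$ outside a set of measure at most $C/N_0$,
\begin{equation}\label{diophantine}
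|n\omega|\ge N_0^{-1}|n|^{-\nu}\quad\text{ for }n\neq0,
\end{equation}
and
\begin{equation}\label{no-nesting}
\Big|\cone\Big(\Gamma_s(\omega,E)\cap\big(S_s^+(\omega,E)-n\omega\big)\Big)\Big|\le\exp(-N_s^{\sigma/2})
\end{equation}
for all $s\ge1$, all $|E|\le E_1$, and all $K_s<|n|\le K_{s+1}$.
\end{lemma}

\begin{proof}
Condition (\ref{diophantine}) fails on a set of measure at most $CN_0^{-1}\sum_{n\ne0}|n|^{-\nu-1}$.
We also remove the set $\Omega'$ of Theorem \ref{theorem-singular}. By (\ref{singular}) and (\ref{tube}), we then have
$|S_s^+(\omega,E)|\le\eta:=2\exp(-N_s^\sigma)$ for $|E|\le E_1$.

Put $\delta=\eta^{1/(4d)}$. Let $\mathcal{T}$ be the set of $(\omega,t)\in\Omega\times\rd$ such that, for some $|E|\le E_1$, the cone over
$\Gamma_s(\omega,E)\cap(S_s^+(\omega,E)-t)$ contains a $\delta$-cube. It has complexity at most $N_s^C$, and $t\in Q(0,R_0+2)$ on $\mathcal{T}$.
For $\omega\notin\Omega'$, Lemma \ref{lemma-sweep} gives $|\mathcal{T}_\omega|\le N_s^C\eta^{1/2}<\delta^d$.
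By Lemma \ref{lemma-many} with $J=1$, we have $n\omega\notin\mathcal{T}_\omega$ for all $K_s<|n|\le K_{s+1}$, unless $\omega$ lies in a further set of measure at most
$$
N_s^{C_2}\big(K_s^{-1}+(3K_{s+1})^\nu\delta\big).
$$
Here $C_2$ does not depend on $b'$. We take $b'>b+C_2+2$. For large $N_0$ the last expression is at most $1/N_s$, and we sum over $s$.
For the remaining $\omega$, the cone in (\ref{no-nesting}) contains no $\delta$-cube.
By (\ref{tube}), its measure is at most $N_s^C\delta\le\exp(-N_s^{\sigma/2})$.
\end{proof}

Since $a$ and $N_0$ may be taken arbitrarily large, almost every $\omega\in\mathbb{R}^{\nu\times d}$ satisfies
(\ref{diophantine}) and (\ref{no-nesting}) for some admissible $a$ and $N_0$.
{\it We fix such $a$, $N_0$ and $\omega$ for the rest of the paper}, and constants may now depend on them.
Define open subsets of $\rd\times\mathbb{R}$ by
$$
\aligned
\mathcal{R}_1&=\big\{(k,E):\ |k|^2+|E|<E_1\big\},\\
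\mathcal{R}_{s+1}&=\big\{(k,E)\in\mathcal{R}_s:\ k+n\omega\notin S_{N_s}(\omega,E)\text{ for }K_s<|n|\le K_{s+1}\big\},
\endaligned
$$
and let $\mathcal{R}_\infty=\bigcap_s\mathcal{R}_s$. Let $\mathcal{O}_s$ be the set of complex $(k',E')$ such that
$|k'-k|+|E'-E|<e^{-4N_{s-1}}$ for some $(k,E)\in\mathcal{R}_s$. Note that $\mathcal{O}_{s+1}\subset\mathcal{O}_s$.

\begin{lemma}\label{lemma-R}
Let $s\ge1$ and $(k,E)\in\mathcal{R}_s$. Then every site with $0<|p|\le K_s$ is $N_{s-1}$-regular in $\zn_*$, and also in $\zn$ if $|p|>N_0$.
Moreover,
\begin{equation}\label{late}
|k|^2+|E|>K_{s+1}^{-2\nu-4}\quad\text{ if }(k,E)\in\mathcal{R}_s\setminus\mathcal{R}_{s+1}.
\end{equation}
In particular, $(0,0)\in\mathcal{R}_\infty$.
\end{lemma}

\begin{proof}
Let $j\ge0$ and suppose that $|k|^2+|E|\le K_{j+1}^{-2\nu-4}$. Put $\varrho=K_{j+1}^{-\nu-1}$.
By (\ref{diophantine}), $|\xi_n|\ge\varrho$ for $0<|n|\le2K_{j+1}$. Also $\varrho\ge\exp(-N_j^{\gamma/2})$ and $|E|\le\mu\varrho^2/2$.
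By Lemma \ref{lemma-elliptic}, every site with $0<|p|\le K_{j+1}$ is $N_j$-regular in $\zn_*$, and also in $\zn$ if $|p|>N_j$.

Taking $j=s$ gives (\ref{late}). Since $E_1\le K_1^{-2\nu-4}$, taking $j=0$ gives the first assertion for $|p|\le K_1$.
If $K_j<|p|\le K_{j+1}$ with $1\le j<s$, then $p$ is $N_j$-regular by the definition of $\mathcal{R}_s$.
As $|p|>N_j$, it is also $N_j$-regular in $\zn_*$. Finally, $N_j\le N_{s-1}$.
\end{proof}

\begin{lemma}\label{lemma-U}
For $s\ge1$, the function $U_s$ is bounded and holomorphic in $\mathcal{O}_s$, and
\begin{align}
\|1_{\zn_*}TU_s\|&\le\exp(-N_s^4)\quad\text{ in }\mathcal{O}_s,\label{residual}\\
\|U_{s+1}-U_s\|&\le\exp(-N_s^3)\quad\text{ in }\mathcal{O}_{s+1}.\label{increment}
\end{align}
\end{lemma}

\begin{proof}
Since $7L_s\le K_s$, Lemma \ref{lemma-R} allows us to apply Lemma \ref{lemma-absorb} with $X=\zn_*$, $N=N_{s-1}$, $L=L_s$ and
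$Y=\Lambda_{6L_s}\setminus\{0\}$. This gives $\|W_s^{-1}\|\le e^{3N_{s-1}}$ and $\|u_s\|_\infty\le e^{4N_{s-1}}$ in $\mathcal{O}_s$.
By (\ref{U-s}), $Tu_s=0$ on $\Lambda_{6L_s}\setminus\{0\}$. As $L_s^\gamma/N_{s-1}\ge N_s^5$, Lemma \ref{lemma-cut} gives (\ref{residual}).

The sequence $u_{s+1}-U_s$ is supported in $\Lambda^{s+1}$, and $U_s$ vanishes outside $\Lambda_{3L_{s+1}}$. Hence
$$
W_{s+1}(u_{s+1}-U_s)=-1_{\Lambda^{s+1}}TU_s,
$$
and so $\|U_{s+1}-U_s\|\le\|u_{s+1}-U_s\|\le\exp(3N_s-N_s^4)$ in $\mathcal{O}_{s+1}$.
\end{proof}

Let $\rho_s=e^{-5N_s}$. Choose $\varphi_s\in C_0^\infty(\mathbb{R}^{d+1})$ such that $\varphi_s=1$ within distance $\rho_s$ of
$\mathcal{R}_{s+1}$, $\varphi_s=0$ beyond distance $3\rho_s$, and $|\nabla^j\varphi_s|\le C_j\rho_s^{-j}$.
For $1\le s\le\infty$, define on $\mathcal{R}_1$
\begin{equation}\label{glue}
U^{(s)}=U_1+\sum_{1\le j<s}\varphi_j\,(U_{j+1}-U_j),
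\end{equation}
and let $\Sigma^{(s)}$ be the Hermitian part of $(TU^{(s)})(0)$. We write $U=U^{(\infty)}$ and $\Sigma=\Sigma^{(\infty)}$.
For finite $s$ the sum telescopes near $\mathcal{R}_s$:
\begin{equation}\label{telescope}
U^{(s)}=U_s\ \text{ and }\ \Sigma^{(s)}=\Sigma_s\quad\text{ within distance }\rho_{s-1}\text{ of }\mathcal{R}_s.
\end{equation}

\begin{theorem}\label{theorem-corrector}
The functions $U$ and $\Sigma$ are $C^\infty$ in $\mathcal{R}_1$ and have the following properties.
\begin{itemize}
\item[\rm(a)] $U(0)=I$, and $|U(n)|\le C_j|k|\,|n|^{-j}$ for $n\neq0$ and all $j\ge0$.
\item[\rm(b)] $\|\Sigma-\Sigma^{(s)}\|_{C^2(\mathcal{R}_1)}\le C\exp(-N_s^2)$ for finite $s$. For all $s\le\infty$, we have
$\Sigma^{(s)}(0,E)=-EI$ and $\nabla_k\Sigma^{(s)}(0,E)=0$.
\item[\rm(c)] $TU=\delta_0\,\Sigma$ at every point of $\mathcal{R}_\infty$.
\item[\rm(d)] $\Sigma(k,E)=\widehat{A}[k,k]-EI+O\big(|k|^3+|E||k|^2\big)$.
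\end{itemize}
\end{theorem}

\begin{proof}
The sequence $\varphi_s(U_{s+1}-U_s)$ is supported in $|n|\le3N_s^{qb}$. By (\ref{increment}) and Cauchy's estimates,
its derivatives in $(k,E)$ of order at most $j$ are bounded by $C_j\exp(-N_s^2)(1+|n|)^{-j}$.
Thus $U$ is smooth, all of its derivatives decrease rapidly in $n$ uniformly on the convex set $\mathcal{R}_1$, and the first part of (b) holds.

At $k=0$ we have $T\delta_0=-E\delta_0$, so $U^{(s)}=\delta_0$ there. This gives (a), and the same bounds for every $U^{(s)}$.
The rest of (b) follows from
\begin{equation}\label{row-zero}
(TU^{(s)})(0)=B_0[k,k]-EI+\sum_{n\neq0}B_{-n}[k,k+n\omega]\,U^{(s)}(n).
\end{equation}

At points of $\mathcal{R}_\infty$, (\ref{telescope}), (\ref{residual}) and Cauchy's estimates show that $(TU)(n)$ and its first derivatives
vanish for $n\neq0$. Hence $(TU)(0)=\sum_nU(n)^*(TU)(n)$ is Hermitian there, which proves (c).

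To prove (d), let $V_j=\partial U/\partial k_j$ at the point $(0,0)\in\mathcal{R}_\infty$. The vanishing of the derivative of $(TU)(n)$ reads
$$
B_n[n\omega,e_j]+\sum_{n'}B_{n-n'}[n\omega,n'\omega]\,V_j(n')=0,
$$
where $e_j$ is the $j$-th coordinate vector. This says that the smooth quasi-periodic matrix
$\chi_j(y)=-i\sum_nV_j(n)e^{in\cdot(\theta+\omega y)}$ solves the corrector equation
$\text{div}\big(A\nabla(y_jI+\chi_j)\big)=0$. Therefore $\widehat{A}$ is the mean value of $A+A\nabla\chi$
(see \cite[Section 2]{Shen}). By (\ref{diophantine}), mean values are averages over $\tn$, so that
$$
\widehat{A}[k,k]=B_0[k,k]+\sum_{n\neq0}B_{-n}[k,n\omega]\,k_jV_j(n).
$$
This symmetric matrix is the quadratic term of (\ref{row-zero}) for $s=\infty$ and $E=0$.
Now (d) follows from (b) and Taylor's formula.
\end{proof}

\section{Bloch waves and proof of Theorems \ref{main-theorem-1} and \ref{main-theorem-2}}

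It remains to solve the equation at the site $n=0$. For a unit vector $v\in\mathbb{C}^m$, let
$h_v^{(s)}(k,E)=v^*\Sigma^{(s)}(k,E)v$. Recall that $\widehat{A}[k,k]\ge\mu|k|^2I$.
By Theorem \ref{theorem-corrector}, there exist $r_0>0$ and $s_1$ such that the set
$\{|k|\le r_0,\ |E|\le r_0^2\}$ is contained in $\mathcal{R}_1$, and on this set
\begin{equation}\label{convex}
\mu I\le\nabla_k^2h_v^{(s)}\le CI,\qquad|\nabla_kh_v^{(s)}|\le\mu,\qquad-2\le\partial_Eh_v^{(s)}\le-\tfrac12
\end{equation}
for all $v$ and all $s_1\le s\le\infty$. Also $h_v^{(s)}(0,E)=-E$ and $\nabla_kh_v^{(s)}(0,E)=0$.

The largest eigenvalue of $\Sigma^{(s)}$ is $\max_vh_v^{(s)}$. Along a ray $k=r\be$, its difference quotients
with respect to $r^2$ lie in $[\mu/2,C]$, and those with respect to $E$ lie in $[-2,-1/2]$.
Let $E_0\le\mu r_0^2/4$; we will decrease $E_0$ finitely many times.
For $0<E\le E_0$, this eigenvalue vanishes at exactly one $r=r^{(s)}(\be,E)\in(0,r_0)$. We write $r(\be,E)=r^{(\infty)}(\be,E)$.
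Then $r^{(s)}(\be,E)^2$ is comparable to $E$, and $E\mapsto r(\be,E)^2$ is increasing and bi-Lipschitz, uniformly in $\be$.
By Theorem \ref{theorem-corrector}(b), after increasing $s_1$,
\begin{equation}\label{close}
|r^{(s)}(\be,E)-r(\be,E)|\le C\exp(-N_s^2/2)\le e^{-N_s}\quad\text{ for }s\ge s_1.
\end{equation}

\begin{proof}[\bf Proof of Theorem \ref{main-theorem-2}]
For $0<E\le E_0$, let $\Xi_E$ be the set of $\be\in\mathbb{S}^{d-1}$ such that $(k,E)\in\mathcal{R}_\infty$, where $k=r(\be,E)\be$.
For $\be\in\Xi_E$, choose a unit vector $v$ with $\Sigma(k,E)v=0$. By Theorem \ref{theorem-corrector}(c), $T(Uv)=0$.
In view of (\ref{duality}), the function (\ref{bloch}) with
$$
\phi(\theta)=\sum_{n\neq0}U(n)v\,e^{in\cdot\theta}
$$
solves $\mathcal{L}_1\psi=E\psi$. The estimates (\ref{bloch-estimate}) follow from parts (a) and (d) of the same theorem.

To prove (\ref{directions}), let $\be\notin\Xi_E$ and $k=r(\be,E)\be$. Then $(k,E)\in\mathcal{R}_s\setminus\mathcal{R}_{s+1}$ for some $s\ge1$,
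and $k+n\omega\in S_{N_s}(\omega,E)$ for some $K_s<|n|\le K_{s+1}$. By (\ref{late}),
\begin{equation}\label{large-s}
N_s\ge E^{-c}
\end{equation}
for some $c>0$. In particular, $s\ge s_1$ if $E_0$ is small. Let $k'=r^{(s)}(\be,E)\be$.
By (\ref{close}), we have $k'+n\omega\in S_s^+(\omega,E)$ and $|k'-k|<\rho_{s-1}/2$.
Hence $\Sigma^{(s)}=\Sigma_s$ near $(k',E)$ by (\ref{telescope}), and $k'\in F_s(\omega,E)$.

We claim that $k'$ is a round point of $F_s(\omega,E)$. Choose a unit vector $v$ with $h_v^{(s)}(k',E)=0$, and put
$z=\mu^{-1}\nabla_kh_v^{(s)}(k',E)$. If $k''\in F_s(\omega,E)$ is close to $k'$, then (\ref{convex}) gives
$$
0\ge h_v^{(s)}(k'',E)\ge\mu\,z\cdot(k''-k')+\tfrac12\mu\,|k''-k'|^2.
$$
Thus $k''$ lies in the closed ball with center $k'-z$ and radius $|z|\le1$, which has $k'$ on its boundary.
This ball is contained in a unit ball with the same property, and the claim follows.

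We have shown that $k'\in\Gamma_s(\omega,E)\cap(S_s^+(\omega,E)-n\omega)$. The cone in (\ref{no-nesting}) therefore contains the segment
$\{t\be:0\le t\le c\sqrt E\}$. For given $s$ and $n$, the directions with this property form a set of measure at most
$CE^{-d/2}\exp(-N_s^{\sigma/2})$. Summing over $n$, and over $s$ subject to (\ref{large-s}), we obtain
$$
|\mathbb{S}^{d-1}\setminus\Xi_E|\le\sum_{s:\,N_s\ge E^{-c}}N_s^C\exp(-N_s^{\sigma/2}).
$$
This gives (\ref{directions}), with a smaller $c$, if $E_0$ is small.
\end{proof}

We now superpose the Bloch waves. For $0<E\le E_0$ and $k=r(\be,E)\be$, put $\lambda(k)=E$, and put $\lambda(0)=0$.
This defines a continuous function $\lambda$ near the origin. Consider the Borel sets
$$
\mathcal{K}=\big\{r(\be,E)\be:\ 0<E\le E_0,\ \be\in\Xi_E\big\},\qquad
\mathcal{K}_I=\{k\in\mathcal{K}:\ \lambda(k)\in I\}.
$$
In the coordinates $(\be,E)$, the measure $dk$ is comparable to $E^{\frac d2-1}\,dE\,d\be$. By (\ref{directions}), if $E_0$ is small,
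\begin{equation}\label{K-measure}
|\mathcal{K}_I|\ge c\int_IE^{\frac d2-1}\,dE\quad\text{ and }\quad|B(0,r)\setminus\mathcal{K}|\le\exp(-r^{-c})
\end{equation}
for all Borel sets $I\subset[0,E_0]$ and all small $r>0$.

For $k\in\mathcal{K}$, choose the unit vector $v(k)\in\ker\Sigma(k,\lambda(k))$ measurably, with $v=1$ if $m=1$.
Let $\psi_k$ be the corresponding solution (\ref{bloch}), and let $\mathcal{F}f=\widehat f$ be the unitary Fourier transform.
For a scalar function $g\in L^2(\mathcal{K})$, extended by zero, define
$$
\mathcal{Z}g(x)=(2\pi)^{-d/2}\int_{\mathcal{K}}g(k)\,\psi_k(x)\,dk.
$$

\begin{lemma}\label{lemma-packet}
For every $\theta\in\tn$ and every bounded Borel function $\Phi$,
\begin{equation}\label{packet}
\|\mathcal{Z}g-\mathcal{F}^{-1}(gv)\|\le C\,\big\||k|\,g\big\|\quad\text{ and }\quad
\Phi(\mathcal{L}_1)\mathcal{Z}g=\mathcal{Z}\big(\Phi(\lambda)g\big).
\end{equation}
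Moreover, the average of $\mathcal{Z}g$ over $\theta\in\tn$ is $\mathcal{F}^{-1}(gv)$.
\end{lemma}

\begin{proof}
Let $v_n(k)=U(n)v(k)$, where $U$ is evaluated at $(k,\lambda(k))$. Then $v_0=v$ and
$$
\mathcal{Z}g(x)=\sum_ne^{in\cdot(\theta+\omega x)}\,\mathcal{F}^{-1}(gv_n)(x).
$$
By Theorem \ref{theorem-corrector}(a), the series converges in $H^2(\rd)$ uniformly in $\theta$.
This gives the first estimate and the statement about the average.
Since $\mathcal{L}_1\psi_k=\lambda(k)\psi_k$, we have $\mathcal{L}_1\mathcal{Z}g=\mathcal{Z}(\lambda g)$.
Thus the bounded operator $\mathcal{Z}$ intertwines the resolvents of $\mathcal{L}_1$ and of multiplication by $\lambda$.
By the spectral theorem, it intertwines all bounded Borel functions of these operators.
\end{proof}

\begin{proof}[\bf Proof of Theorem \ref{main-theorem-1}]
If $E_0$ is small, (\ref{packet}) gives $\frac12\|g\|\le\|\mathcal{Z}g\|\le2\|g\|$.
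Let $I\subset[0,E_0]$ be a Borel set and $P=1_I(\mathcal{L}_1)$. By (\ref{packet}), $P\mathcal{Z}g=\mathcal{Z}g$ for $g\in L^2(\mathcal{K}_I)$.
If $I$ is an interval of positive length, then $|\mathcal{K}_I|>0$ by (\ref{K-measure}), and hence $P\neq0$.
As the spectrum is closed, it contains $[0,E_0]$ for every $\theta$.
Since $\mathcal{L}_\varep$ is unitarily equivalent to $\varep^{-2}\mathcal{L}_1$, we obtain (\ref{no-gap}).

To see (\ref{dos}), let $f\in L^2(\rd;\mathbb{C}^m)$ and $g=1_{\mathcal{K}_I}v^*\widehat f$. By Lemma \ref{lemma-packet},
$$
\|g\|^2=\fint_{\tn}\langle f,\mathcal{Z}g\rangle\,d\theta=\fint_{\tn}\langle Pf,\mathcal{Z}g\rangle\,d\theta
\le2\|g\|\fint_{\tn}\|Pf\|\,d\theta.
$$
Hence $\int_{\mathcal{K}_I}|v^*\widehat f|^2\,dk\le4\fint_{\tn}\|Pf\|^2\,d\theta$. We sum this over an orthonormal basis $\{f_j\}$ of
$L^2(Y_0;\mathbb{C}^m)$. By Parseval's identity, $\sum_j|v(k)^*\widehat f_j(k)|^2=(2\pi)^{-d}$.
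It follows that $|\mathcal{K}_I|\le4(2\pi)^d\mathcal{D}(I)$, which together with (\ref{K-measure}) gives (\ref{dos}).
\end{proof}

\section{Convergence rates for all times}

In this section $m=1$, so that $\lambda_0(k)=\widehat{A}k\cdot k$. Since $\Sigma(k,\lambda(k))=0$, the implicit function theorem and
Theorem \ref{theorem-corrector}(d) show that $\lambda$ is $C^\infty$ near the origin, with $\lambda(k)=\lambda_0(k)+O(|k|^3)$.
Let $\varphi\in C_0^\infty(B(0,2))$ be a real function equal to one on $B(0,1)$. We replace $\lambda$ by the function
$\lambda_0+\varphi(k/r_1)(\lambda-\lambda_0)$ on $\rd$. Then
\begin{equation}\label{symbol}
|\lambda-\lambda_0|+|k|\,|\nabla(\lambda-\lambda_0)|\le C\,|k|^3\,1_{B(0,2r_1)},
\end{equation}
where $C$ is independent of $r_1$. We fix $r_1$ so small that $\lambda\ge\lambda_0/2$ and the map
$$
\Psi(k)=\big(\lambda(k)/\lambda_0(k)\big)^{1/2}\,k,\qquad\Psi(0)=0,
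$$
satisfies $|\nabla\Psi-I|\le1/2$. We then decrease $E_0$ so that $\mathcal{K}\subset B(0,r_1)$.
The values of $\lambda$ on $\mathcal{K}$ are unchanged.

\begin{proof}[\bf Proof of Theorem \ref{main-theorem-3}]
We may assume that $\varep$ is small, since otherwise both estimates are trivial. Let $g=1_{\mathcal{K}}\widehat f$.
By Lemma \ref{lemma-packet},
$$
\Phi(\mathcal{L}_1)f-\Phi(\lambda(D))f
=\Phi(\mathcal{L}_1)(f-\mathcal{Z}g)+\big\{\mathcal{Z}(\Phi(\lambda)g)-\mathcal{F}^{-1}(\Phi(\lambda)\widehat f)\big\},
$$
and each of the two terms has norm at most $C\|\nabla f\|+\|\widehat f\|_{L^2(\rd\setminus\mathcal{K})}$.
After rescaling, the left hand side of (\ref{global}) is therefore bounded by
$$
C\varep\,\|\nabla f\|+2\Big(\int_{\varep\xi\notin\mathcal{K}}|\widehat f(\xi)|^2\,d\xi\Big)^{1/2}.
$$
The region $|\xi|\ge\varep^{-1/2}$ contributes at most $\varep^2\|\nabla^2f\|^2$ to the integral.
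By (\ref{K-measure}), the remaining region contributes at most
$$
\varep^{-d}\,|B(0,\varep^{1/2})\setminus\mathcal{K}|\,\|f\|_{L^1}^2\le C\varep^2\|f\|_{L^1}^2.
$$
This proves (\ref{global}).

To prove (\ref{local}), put $\lambda_\varep(\xi)=\varep^{-2}\lambda(\varep\xi)$ and $\Psi_\varep(\xi)=\varep^{-1}\Psi(\varep\xi)$.
Then $\Psi_\varep$ is a $C^1$ diffeomorphism of $\rd$, and $\lambda_\varep=\lambda_0\circ\Psi_\varep$. By (\ref{symbol}),
$$
|\nabla\Psi_\varep(\xi)-I|\le\min\big(C\varep|\xi|,\tfrac12\big),\qquad
|\Psi_\varep(\xi)-\xi|\le|\xi|\min\big(C\varep|\xi|,\tfrac12\big).
$$
Let $H_x(\xi)=(2\pi)^{-d/2}e^{ix\cdot\xi}\widehat f(\xi)$. A change of variables gives
$$
\Phi(\mathcal{L}_0)f(x)-\Phi(\lambda_\varep(D))f(x)
=\int_{\rd}\Phi(\lambda_\varep(\xi))\Big\{H_x(\Psi_\varep(\xi))\det\nabla\Psi_\varep(\xi)-H_x(\xi)\Big\}\,d\xi.
$$
If $f$ is a Schwartz function, the expression in braces is bounded by $C_f\,\varep\,(1+|x|)(1+|\xi|)^{-d-1}$.
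The integral is thus at most $C_f\,\varep\,(1+|x|)$, uniformly in $\Phi$.
Combining this with (\ref{global}), we obtain (\ref{local}).
\end{proof}

\end{document}
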